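\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\poly}{X^{O(1)}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\true}{\texttt{true}}
\newcommand{\false}{\texttt{false}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}

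\begin{document}

\title{Deciding isogeny of Jacobians over a number field\\ in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm that decides whether the Jacobians of two curves over a number field $K$ are isogenous over $K$. Its running time is polynomial in the length of the input, with both the genus and the field allowed to vary, and it relies on no unproved hypothesis. It follows that equality of the $L$-functions of two curves can be decided in polynomial time. The main step is to show that two abelian varieties must be isogenous once their periods satisfy the equations of an isogeny to polynomially many digits. For this we prove a lower bound for simultaneous linear forms in periods whose logarithm is polynomial in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective curve over a number field $K$, with Jacobian $J$. Much of the arithmetic of $C$ depends only on the $K$-isogeny class of $J$, including its $L$-function, its Mordell--Weil rank, and its $\ell$-adic Galois representations. By a theorem of Faltings \cite{Faltings}, these representations in turn determine the isogeny class. Anyone who tabulates curves, or tries to match them with automorphic forms, therefore meets the following problem.

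\vspace{4pt}
\noindent\textbf{Problem:} Given curves $C_1$ and $C_2$ over $K$, decide whether their Jacobians are isogenous over $K$.
\vspace{4pt}

The field $K=\Q(\alpha)$ is specified by the minimal polynomial of an algebraic integer $\alpha$. A curve is specified by a nonconstant squarefree polynomial $f\in\Z[\alpha][x,y]$, and is the smooth projective model of $f=0$. We allow arbitrary singularities, and $f$ may be reducible, in which case the Jacobian is $\mathrm{Pic}^0$ of a disconnected curve. Polynomials are given by dense lists of coefficients, written in binary.

The Problem is known to be decidable. One can compare reductions at finitely many primes, as Achter does \cite{Achter}, but even under the generalized Riemann hypothesis (GRH) his bound on the primes is exponential in the square of the genus $g$. One can also search for an isogeny, using the estimates of Masser and W\"ustholz \cite{MW2}, but the known bounds on its degree are at least exponential in $g$. Our main result removes these exponentials.

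\begin{theorem}\label{thm:main}
Given curves $C_1$ and $C_2$ over a number field $K$, Algorithm~\ref{alg:main} returns \true{} if and only if their Jacobians are isogenous over $K$. It is deterministic, and on inputs of length $X$ it uses $\poly$ bit operations, where the implied constant is absolute.
\end{theorem}

\begin{corollary}\label{cor:L}
Given curves $C_1/K_1$ and $C_2/K_2$ over number fields, one can decide in deterministic polynomial time whether their Jacobians have the same $L$-function.
\end{corollary}

Our strategy begins with a standard numerical procedure. We compute period matrices $\Pi_1,\Pi_2$ to high precision, and use lattice reduction to find matrices $M$ over $K$ and $R$ over $\Z$ with $M\Pi_1\approx \Pi_2R$. One would normally go on to certify this relation by computing a correspondence between the curves, but that correspondence might have exponential degree. We do not certify the relation at all. Instead we prove that a sufficiently accurate invertible relation implies that \emph{some} isogeny exists.

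To state this precisely, fix an embedding $K\subseteq\C$, and let $\Lambda_A\subseteq\Lie(A)_\C$ be the period lattice of a principally polarized abelian variety $A/K$. We write $h(A)$ for the stable Faltings height, measure lengths with the Riemann form, and use $h(M)$ for the logarithmic height of a linear map; see \S\ref{sec:norms}.

\begin{theorem}\label{thm:gap}
There is an absolute effective constant $c$ with the following property. Let $A_1,A_2$ be principally polarized abelian varieties of dimension $g$ over $K$. Let $M\colon\Lie(A_1)\to\Lie(A_2)$ be $K$-linear, and let $R\colon\Lambda_{A_1}\to\Lambda_{A_2}$ be an injective homomorphism, extended $\R$-linearly. Suppose that
\[
X\ge\max\bigl(2,\,g,\,[K:\Q],\,h(A_1),\,h(A_2),\,h(M),\,\log\|R\|\bigr)
\qquad\text{and}\qquad \|M-R\|\le\exp(-X^c).
\]
Then $A_1$ and $A_2$ are isogenous over $K$.
\end{theorem}

The point of Theorem~\ref{thm:gap} is that $c$ does not depend on $g$. The explicit bounds for linear forms in abelian logarithms due to Gaudron \cite{Gaudron} and to Bosser and Gaudron \cite{BG} have constants that grow at least exponentially with the dimension, so they would require exponentially many digits. We first cancel the common isogeny factors of $A_1$ and $A_2$. The relation that remains says that a short period of an auxiliary abelian variety is close to a subspace $W$ which meets the Lie algebra of each abelian subvariety in at most half its dimension. For such subspaces we prove an interpolation estimate with linear dependence on the dimension (Proposition~\ref{prop:interp}), and from it a lower bound for the distance to a period (Theorem~\ref{thm:forms}).

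These results are proved in Section~\ref{sec:background}. Section~\ref{sec:old} reviews earlier approaches to the Problem, and the algorithm is presented and analyzed in Section~\ref{sec:new}.

\section{Theoretical background}\label{sec:background}

Throughout, $K\subseteq\C$ is a number field of degree $d$, and $X\ge2$ is a real number. All implied constants are absolute and effective. We call a quantity \emph{moderate} if its absolute value is at most $\exp(\poly)$. A principally polarized abelian variety $A/K$ is \emph{bounded by $X$} if $d$, $\dim A$ and $h(A)$ are at most $X$. Products carry the product polarization.

\subsection{Norms and heights}\label{sec:norms}

We work over a finite extension $K'$ of $K$, which we enlarge as needed and whose degree never enters our estimates. Sums over its places are normalized:
\[
\sum_v c_v:=\frac1{[K':\Q]}\Bigl(\sum_{\mathfrak p}[K'_{\mathfrak p}:\Q_p]\,c_{\mathfrak p}+\sum_{\sigma\colon K'\to\C}c_\sigma\Bigr),
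\qquad |p|_{\mathfrak p}=1/p .
\]
The embeddings that extend a given embedding of $K$ have total weight $1/d$. A hermitian vector bundle $V$ over $\OO_{K'}$ has a norm at each place, and its degree is $\adeg V:=-\sum_v\log\|v_1\wedge\cdots\wedge v_n\|_v$ for any $K'$-basis $v_1,\dots,v_n$. Its slope is its degree divided by its rank. Subspaces and quotients carry the induced norms, and the degree is additive in exact sequences.

The height of a linear map $M\colon V\to V'$ is $h(M):=\sum_v\log^+\|M\|_v$, where $\|M\|_v$ is the operator norm. We have
\begin{equation}\label{eq:subadd}
h(MM')\le h(M)+h(M'),\qquad h(M_1+\cdots+M_k)\le\log k+\sum_i h(M_i),\qquad \log\|M\|_\sigma\le d\,h(M),
\end{equation}
the last when $M$ and the archimedean norms are defined over $K$. If $M$ is an isomorphism in rank $n$, then $\sum_v\log\|\det M\|_v=\adeg V-\adeg V'$ and $\log^+\|M^{-1}\|_v\le n\log^+\|M\|_v-\log\|\det M\|_v$. Hence
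\begin{equation}\label{eq:inverse}
\adeg V-\adeg V'\le n\,h(M),\qquad h(M^{-1})\le n\,h(M)+|\adeg V-\adeg V'|.
\end{equation}

Let $A/K$ be principally polarized of dimension $n$. We make $\Lie(A)$ a hermitian bundle using a semiabelian model over $\OO_{K'}$ and the Riemann forms. Each period lattice has covolume $1$, and $h(A)=-\adeg\Lie(A)$ in the normalization of Faltings. The height is additive in products and invariant under duality, and it satisfies Bost's bound $h(A)\ge-3n/2$. For an abelian subvariety $B\subseteq A$ we have $\deg B=(\dim B)!\covol\Lambda_B$ and
\begin{equation}\label{eq:subvariety}
h(B)\le h(A)+O\bigl(n(1+\log\covol\Lambda_B)\bigr).
\end{equation}
For these facts see \cite[\S\S2--3]{GR}. We also need the following forms of the matrix lemma and the period theorem of Masser and W\"ustholz \cite{MW1}.

\begin{theorem}[{Autissier \cite{Autissier}, Gaudron--R\'emond \cite[Thms.~1.1 and 1.3]{GR}}]\label{thm:GR}
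Let $A/K$ be principally polarized of dimension $n$.
\begin{enumerate}[(1)]
\item If $\rho_\sigma$ is the length of a shortest nonzero period of $A$ at $\sigma\colon K\to\C$, then $\sum_\sigma\rho_\sigma^{-2}\le14d\max(1,h(A),\log n!)$.
\item If $A_\omega$ is the smallest abelian subvariety of $A_\C$ whose Lie algebra contains the nonzero period $\omega$, then with $d'=3^{16n^4}d$ we have
\[
(\deg A_\omega)^{1/\dim A_\omega}\le195\,n^{2n+9}d'\|\omega\|^2\max\bigl(1,h(A),\log(d'\|\omega\|^2)\bigr).
\]
\end{enumerate}
\end{theorem}

Suppose $A$ is bounded by $X$. Part (1) gives $\rho_\sigma\ge X^{-O(1)}$, and $\rho_\sigma\ge X^{-2}$ once $X$ is large. The Euclidean dual of $\Lambda_A$ is $i\Lambda_A$, so by transference \cite{Banaszczyk} the last successive minimum of $\Lambda_A$ is at most $2n$ divided by the first. Thus $\Lambda_A$ has a basis of vectors of length $\poly$, which we call a \emph{short basis}. By Cramer's rule, a map between period lattices has moderate norm if and only if its matrix in short bases has moderate entries.

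\begin{theorem}[{Bost \cite[Thm.~4.10]{BostDuke}, \cite[\S4]{BostBourbaki}}]\label{thm:Bost}
Let $L$ be a symmetric ample line bundle on an abelian variety $A$ of dimension $n$ over a number field. For a suitable $K'$ there is a semiabelian model $\mathcal G$ of $A$ over $\OO_{K'}$, with possibly disconnected fibers, and a hermitian line bundle $\mathcal L$ on $\mathcal G$ extending $L$, with the following properties. The curvature of $\mathcal L$ is translation invariant, and $\mathcal L$ is isometrically trivial along the zero section. The bundle $E=H^0(\mathcal G,\mathcal L)$, with its $L^2$ norms for the Haar probability measures, is semistable of slope
\[
-\tfrac12h(A)+\tfrac14\log\bigl(h^0(A,L)/(2\pi^2)^n\bigr).
\]
In particular, every nonzero quotient of $E$ has slope at least $-h(A)/2-n$.
\end{theorem}

\subsection{Generators of the endomorphism algebra}

An endomorphism $\varphi$ of $A$ acts on $\Lie(A)$ with norm at most $1$ at every finite place. At every infinite place its norm is the same number $\|\varphi\|$, namely the square root of the largest eigenvalue of $\varphi^\dagger\varphi$, where $\dagger$ is the Rosati involution. Its differential therefore has height $\log^+\|\varphi\|$. The next result is a form of the Masser--W\"ustholz endomorphism estimate; we include the proof in order to track the dimension.

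\begin{proposition}\label{prop:gens}
If $A$ is bounded by $X$, then $\End_K(A)\otimes\Q$ is spanned by endomorphisms of moderate norm.
\end{proposition}
\begin{proof}
Let $n=\dim A$. Let $\mathcal D=\End(A_\C)\otimes\Q$, a semisimple subalgebra of $\End(\Lambda_A\otimes\Q)$, and let $\mathcal D'$ be its commutant. A short basis $\omega=(\lambda_1,\dots,\lambda_{2n})$ is a period of $A^{2n}$. It identifies the period lattice of $A^{2n}$ with $\End(\Lambda_A)$, in such a way that $\omega$ corresponds to $1$. By the double centralizer theorem, abelian subvarieties of $A^{2n}_\C$ correspond to left $\mathcal D'$-submodules of $\End(\Lambda_A\otimes\Q)$. The period lattice of $(A^{2n})_\omega$ is therefore $\mathcal D'\cap\End(\Lambda_A)$.

By Theorem~\ref{thm:GR}, this lattice has moderate covolume and minimum at least $X^{-O(1)}$. Minkowski's second theorem shows that $\mathcal D'$ is spanned by integer matrices with moderate entries. By Cramer's rule the same holds for its commutant $\mathcal D$, and these matrices are endomorphisms of $A_{\overline K}$ of moderate norm.

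The Galois group of $K$ acts on $\End(A_{\overline K})$ through a finite group $\Gamma$, preserving norms. Since this lattice has rank at most $4n^2$, reduction modulo $3$ gives $\#\Gamma\le3^{16n^4}$. Applying $\sum_{\gamma\in\Gamma}\gamma$ to our spanning set proves the proposition.
\end{proof}

\subsubsection*{Application to isogeny testing}
The homomorphisms between two Jacobians are spanned by elements whose matrices have polynomially many digits. Lattice reduction will not miss them, even if their degrees are exponential.

\subsection{Interpolation along a subspace}

Let $G$ be a complex abelian variety. We call a subspace $W\subseteq\Lie(G)$ \emph{thin} if
\begin{equation}\label{eq:thin}
2\dim(W\cap\Lie(B))\le\dim B
\end{equation}
for every abelian subvariety $B\subseteq G$, including $B=G$.

\begin{lemma}\label{lem:descent}
If $G$ and $W$ are defined over $K$ and \eqref{eq:thin} holds for all $B$ defined over $K$, then $W_\C$ is thin.
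\end{lemma}
\begin{proof}
The function $\phi(B)=2\dim(W_\C\cap\Lie(B))-\dim B$ satisfies $\phi(B+B')+\phi((B\cap B')^0)\ge\phi(B)+\phi(B')$. So a sum of subvarieties that maximize $\phi$ also maximizes it, and there is a unique largest maximizer. Like every abelian subvariety of $G_\C$, it is defined over $\overline K$, and by uniqueness it is defined over $K$. Hence $\max\phi\le0$.
\end{proof}

We identify sections of a line bundle on $G$ with theta functions on $\Lie(G)$, using the canonical factor of automorphy.

\begin{proposition}\label{prop:interp}
Let $L$ be an ample line bundle on a complex abelian variety $G$ of dimension $n$, let $W$ be thin, and let $t\ge1$ and $D>3nt$ be integers. Then every polynomial of degree less than $t^2$ on $W$ agrees, up to terms of degree at least $t^2$, with the restriction to $W$ of a theta function for $L^D$.
\end{proposition}

The proof bounds a weighted Seshadri constant by the differentiation method of Ein, K\"uchle and Lazarsfeld \cite{EKL} and Nakamaye \cite{Nakamaye}. Fischler and Nakamaye \cite{FN} used that method, together with vanishing theorems, for interpolation in all tangent directions, and they note that their argument does not cover proper subspaces. The earlier estimate of Fischler \cite{Fischler} allows proper subspaces, but its constants are not explicit.

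\begin{proof}
Choose linear coordinates $x_1,\dots,x_r,y_1,\dots,y_{n-r}$ on $\Lie(G)$ with $W=\{y=0\}$. Give each $x_i$ weight $1$ and each $y_j$ weight $t^2$, and give partial derivatives the corresponding weights. For a section $s$ and a point $p\in G$, let $\nu_p(s)$ be the least weight of a monomial in the Taylor series of $s$ at $p$. Let $\fa=(y)+\mathfrak m_0^{t^2}$, an ideal sheaf cosupported at $0$. We must show that $H^0(G,L^D)\to L^D\otimes\OO_G/\fa$ is surjective.

For an irreducible curve $C\subseteq G$, let $\mu(C)$ be the degree of the divisor cut out by $\fa$ on the normalization of $C$. If $\fa$ has order $\mu$ on a branch of $C$ at $0$, then a monomial of weight $w$ has order at least $w\mu/t^2$ on that branch. We claim that
\begin{equation}\label{eq:seshadri}
\mu(C)\le3t\,(L\cdot C).
\end{equation}
Suppose not; then $0\in C$. The restriction of $\fa$ to an abelian subvariety $B$ is the ideal attached in the same way to the thin subspace $W\cap\Lie(B)$. In proving the claim we may therefore assume that $C$ generates $G$.

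Let $m$ be a large integer and put $q=mt$. As $m\to\infty$, the number of monomials of weight at most $nq$ is asymptotic to
\[
\frac{(nmt)^n}{n!\,t^{2(n-r)}}\le\frac{(nm)^n}{n!}\le(em)^n,
\]
because $2r\le n$. Since $h^0(G,L^{3m})\ge(3m)^n$, there is a nonzero section $s$ of $L^{3m}$ with $\nu_0(s)>nq$. The sets $Z_j=\{p:\nu_p(s)>jq\}$ are closed analytic, hence algebraic, and
\[
0\in Z_n\subseteq\cdots\subseteq Z_0\ne G.
\]
Thus $\dim Z_j=\dim Z_{j+1}$ for some $j<n$, and these two sets share an irreducible component $V$.

Let $p\in V$, and suppose that $p+C\not\subseteq Z_j$. The minimum $w$ of $\nu(s)$ along $p+C$ is then at most $jq$. Some derivative $\partial s$ of weight $w$ is not identically zero on $p+C$, while all derivatives of smaller weight are. By the Leibniz rule, $\partial s$ is a nonzero section of $L^{3m}$ on $p+C$. Its Taylor series at $p$ involves only monomials of weight greater than $(j+1)q-w\ge q$. Counting its zeros gives $3m(L\cdot C)\ge q\mu(C)/t^2$, which is \eqref{eq:seshadri}, contrary to our assumption.

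It follows that $V+C\subseteq Z_j$. This set is irreducible and contains $V$, so $V+C=V$. As $C$ generates $G$, we get $V=G$, a contradiction. This proves \eqref{eq:seshadri}.

Now let $\pi\colon G'\to G$ be a log resolution of $\fa$ that is an isomorphism away from $0$, and write $\fa\OO_{G'}=\OO_{G'}(-F)$. The class $3t\pi^*L-F$ is nef. Indeed, it is nonnegative on contracted curves because $\OO_{G'}(-F)$ is relatively globally generated, and on all other curves by \eqref{eq:seshadri}. Hence $D\pi^*L-nF$ is nef and big. Since $K_G$ is trivial, Kawamata--Viehweg vanishing \cite[Thm.~4.3.1]{Lazarsfeld} and the Leray spectral sequence give
\[
H^1(G,L^D\otimes\mathcal J)=0,\qquad\text{where }\mathcal J=\pi_*\OO_{G'}(K_{G'/G}-nF)
\]
is the multiplier ideal of $\fa^n$. So $H^0(G,L^D)$ surjects onto $L^D\otimes\OO_G/\mathcal J$, which is supported at $0$. Finally, $\mathcal J\subseteq\fa$ by Skoda's theorem \cite[Thm.~9.6.21]{Lazarsfeld}, because $n=\dim G$.
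\end{proof}

\subsection{Linear forms in periods}

For a $K$-subspace $W\subseteq\Lie(G)$ we put $h(W):=-\adeg W$.

\begin{theorem}\label{thm:forms}
Let $G/K$ be a principally polarized abelian variety bounded by $X$. Let $W\subseteq\Lie(G)$ be a $K$-subspace such that $W_\C$ is thin and $h(W)\le X$. If $X$ exceeds an absolute constant, then every nonzero $u\in\Lambda_G$ with $\|u\|\le X$ satisfies
\[
\dist(u,W_\C)\ge\exp(-X^{29}).
\]
\end{theorem}

The proof uses the slope method of Bost \cite{BostBourbaki} and extrapolation along a period, as in \cite{PW}. Proposition~\ref{prop:interp} takes the place of the usual zero estimate.

\begin{proof}
Let $n=\dim G$ and $r=\dim W$. Suppose that $u=w+\delta$ with $w\in W_\C$ orthogonal to $\delta$ and $\|\delta\|<\exp(-X^{29})$. Since $\|u\|\ge X^{-2}$, we have $X^{-2}/2\le\|w\|\le X$, and in particular $r\ge1$. Set
\[
S=\lceil X^4\rceil,\qquad t=\lfloor X^{12}\rfloor,\qquad T=t^2,\qquad D=4nt .
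\]
Let $L$ be a symmetric line bundle over $K'$ that defines the polarization, and let $E$ be the bundle that Theorem~\ref{thm:Bost} attaches to $L^D$.

\smallskip\noindent\emph{The determinants.}
Given a basis $w_1,\dots,w_r$ of $W$ and $\tau\in\Z_{\ge0}^r$, let $\partial^\tau=\partial_{w_1}^{\tau_1}\cdots\partial_{w_r}^{\tau_r}$, a product of invariant derivations. Let $E_\ell\subseteq E$ consist of the sections $s$ with $\partial^\tau s(0)=0$ for $|\tau|<\ell$. For $s\in E_\ell$ and $|\tau|=\ell$, the value $\partial^\tau s(0)\in0^*L^D=K'$ does not depend on the local trivialization used to compute it.

Let $N_\ell$ be the number of $\tau$ with $|\tau|=\ell$, and fix $\ell<T$. By Proposition~\ref{prop:interp}, the quotient $E_\ell/E_{\ell+1}$ has rank $N_\ell$, and for any basis $(s_i)$ of it the matrix $(\partial^\tau s_i(0))_{|\tau|=\ell,\,i}$ is nonsingular. Define
\[
\Delta_{\ell,v}=\frac{|\det(\partial^\tau s_i(0))|_v}{\|s_1\wedge\cdots\wedge s_{N_\ell}\|_v\,\|w_1\wedge\cdots\wedge w_r\|_v^{\ell N_\ell/r}} .
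\]
Since $\det\mathrm{Sym}^\ell=\det^{\ell N_\ell/r}$ on $\mathrm{GL}_r$, this number is independent of both bases, and may be computed with bases over the completion at $v$. The product formula gives
\begin{equation}\label{eq:product}
\adeg(E_\ell/E_{\ell+1})=\sum_v\log\Delta_{\ell,v}+\frac{\ell N_\ell}{r}h(W)\le\sum_v\log\Delta_{\ell,v}+N_\ell X^{25}.
\end{equation}

At a finite place we take integral bases. The derivations then extend to the model, so $\Delta_{\ell,v}\le1$. At an infinite place $\sigma$ we take orthonormal bases, and lift the $s_i$ to the orthogonal complement of $E_{\ell+1}$ in $E_\ell$. Hadamard's inequality gives
\begin{equation}\label{eq:hadamard}
\Delta_{\ell,\sigma}\le\prod_{|\tau|=\ell}\ \sup_\theta|\partial^\tau\theta(0)|,
\end{equation}
where $\theta$ runs over the theta functions of the sections in $E_\ell\otimes_\sigma\C$ of $L^2$ norm $1$.

\smallskip\noindent\emph{A bound at every infinite place.}
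The pointwise norm of a section is $\|s(z)\|=|\theta(z)|\exp(-\pi D\|z\|^2/2)$. For each $z_0$, the function $z\mapsto\|s(z_0+z)\|\exp(\pi D\|z\|^2/2)$ is the modulus of an entire function. An open ball of radius $\eta=X^{-2}/2$ injects into $G_\sigma(\C)$, so for $s$ of $L^2$ norm $1$ the mean value inequality gives
\[
\|s(z_0)\|^2\le n!\,\eta^{-2n}\exp(\pi D\eta^2)\le\exp(2D).
\]
Hence $|\theta(z)|\le\exp(2D(1+\|z\|^2))$. Cauchy's inequality on a polydisc of radius $1/r$ now shows that
\begin{equation}\label{eq:cauchy}
|\partial^\tau\theta(z)|\le(rT)^{T}\exp\bigl(6D(1+\|z\|^2)\bigr)\le U:=\exp(X^{25})
\qquad(|\tau|\le T,\ \|z\|\le11SX).
\end{equation}

\smallskip\noindent\emph{A better bound when $\sigma$ extends $K\subseteq\C$.}
Here we choose $w_1=w/\|w\|$. Let $|\tau|=\ell$, and suppose that $k:=\tau_1\ge1$. Put
\[
\Theta=\partial^{(0,\tau_2,\dots,\tau_r)}\theta,\qquad F(\zeta)=\Theta(\zeta w).
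\]
Let $1\le j\le S$ be an integer. Since $ju$ is a period, the restriction of $\theta$ to $ju+W_\C$ vanishes to order at least $\ell$ at $ju$. The function
\[
\zeta\mapsto\Theta(\zeta w+j\delta)=\Theta(ju+(\zeta-j)w)
\]
therefore vanishes to order at least $k$ at $\zeta=j$. On $|\zeta-j|\le1$ it differs from $F$ by at most $S\|\delta\|U$, by \eqref{eq:cauchy} and Cauchy's inequality. So the Taylor polynomial $F_j$ of $F$ at $j$ of degree less than $k$ satisfies $|F_j|\le2S\|\delta\|U$ on the circle $|\zeta-j|=1/4$.

Let $P(\zeta)=\prod_{j=1}^S(\zeta-j)^k$. For $|\zeta|\le1/2$ the residue theorem gives
\[
F(\zeta)=\frac1{2\pi i}\oint_{|\xi|=10S}\frac{P(\zeta)}{P(\xi)}\frac{F(\xi)\,d\xi}{\xi-\zeta}
-\sum_{j=1}^S\frac1{2\pi i}\oint_{|\xi-j|=1/4}\frac{P(\zeta)}{P(\xi)}\frac{F_j(\xi)\,d\xi}{\xi-\zeta}.
\]
We have $|P(\zeta)|\le(2S)^{kS}$, while $|P(\xi)|\ge(9S)^{kS}$ on the large circle and $|P(\xi)|\ge4^{-kS}$ on the small ones. Since $kS=O(X^{28})$ and $\|\delta\|<\exp(-X^{29})$, it follows that
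\[
|F(\zeta)|\le2(2/9)^{kS}U+2S^2(8S)^{kS}\|\delta\|U\le3\exp(-kS)\,U .
\]
A last application of Cauchy's inequality yields
\begin{equation}\label{eq:gain}
|\partial^\tau\theta(0)|=\|w\|^{-k}|F^{(k)}(0)|\le3(4X^2T)^k\exp(-kS)\,U\le\exp(-\tau_1S+2X^{25}).
\end{equation}
By \eqref{eq:cauchy}, the final bound also holds when $\tau_1=0$.

\smallskip\noindent\emph{Conclusion.}
The mean of $\tau_1$ over all $\tau$ with $|\tau|<T$ is $(T-1)/(r+1)$. The places at which \eqref{eq:gain} applies have total weight $1/d$. We sum \eqref{eq:product} over $\ell<T$, using \eqref{eq:hadamard}, \eqref{eq:cauchy} and \eqref{eq:gain}, and find that the slope of $E/E_T$ is at most
\[
-\frac{S(T-1)}{d(r+1)}+3X^{25}\le-\tfrac12X^{26}+3X^{25}.
\]
By Theorem~\ref{thm:Bost} this slope is at least $-2X$, a contradiction for large $X$.
\end{proof}

\subsection{Approximate homomorphisms}

Let $A,A'$ be principally polarized abelian varieties over $K$. An \emph{approximate homomorphism} $A\to A'$ is a pair $(M,R)$, where $M\colon\Lie(A)\to\Lie(A')$ is $K$-linear and $R\in\Hom(\Lambda_A,\Lambda_{A'})$. Its \emph{size} is $\max(h(M),\log^+\|R\|)$. Its \emph{defect} is the norm of the $\R$-linear map $M-R\colon\Lie(A)_\C\to\Lie(A')_\C$. Pairs are added and composed componentwise. A $K$-homomorphism $\varphi$ gives a pair of size $\log^+\|\varphi\|$ and defect $0$.

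We first treat varieties that have no common isogeny factor.

\begin{lemma}\label{lem:coprime}
Let $A_1,A_2$ be bounded by $X$, of the same dimension $g\ge1$, with $\Hom_K(A_1,A_2)=0$. An approximate homomorphism $(M,R)\colon A_1\to A_2$ of size at most $X$ with $R$ injective has defect at least $\exp(-\poly)$.
\end{lemma}
\begin{proof}
Let $\varepsilon$ be the defect and put $m=2g$. Let $\Pi_i\in\Lambda_{A_i}^m$ be a short basis, written as a row, and let $\mathsf R$ be the matrix of $R$, so that $R\Pi_1=\Pi_2\mathsf R$. The entries of $\mathsf R$ and $\mathsf R^{-1}$ are moderate. We may thus assume that $\varepsilon\|R^{-1}\|<1$, so that $M$ is invertible.

Let $G=A_1^m\times A_2^m$, and let $W\subseteq\Lie(G)$ be the image of the injective map
\[
\iota\colon\Lie(A_1)^m\to\Lie(A_1)^m\oplus\Lie(A_2)^m,\qquad Z\mapsto(Z\mathsf R,\,MZ).
\]
We have $h(\iota)\le\poly$, so \eqref{eq:inverse} gives $h(W)\le m\,h(A_1)+mg\,h(\iota)\le\poly$.

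Every abelian subvariety of $G$ over $K$ is a product $B_1\times B_2$ with $B_i\subseteq A_i^m$, because $\Hom_K(A_1,A_2)=0$. Both projections are injective on $W$, so
\[
\dim(W\cap\Lie(B_1\times B_2))\le\min(\dim B_1,\dim B_2).
\]
By Lemma~\ref{lem:descent}, $W_\C$ is thin. The period $u=(\Pi_1,\Pi_2)$ has length $\poly$, and
\[
u-\iota(\Pi_1\mathsf R^{-1})=\bigl(0,\,(R\Pi_1-M\Pi_1)\mathsf R^{-1}\bigr)
\]
has length at most $\varepsilon\exp(\poly)$. Now apply Theorem~\ref{thm:forms}, with $X$ replaced by a fixed power of $X$.
\end{proof}

To cancel common factors we work in the algebra generated by a set of approximate endomorphisms. For a $\Q$-algebra $\cA$, let $[\cA,\cA]$ denote the $\Q$-span of the commutators $ab-ba$. For a product $A=A_1\times\cdots\times A_k$, let $e_i\in\End_K(A)$ be the projector onto $A_i$.

\begin{lemma}\label{lem:commutator}
Let $A=A_1\times\cdots\times A_k$ be bounded by $X$. Let $\cA\subseteq\End(\Lambda_A\otimes\Q)$ be the $\Q$-algebra generated by the $e_i$ and by the second components of some approximate endomorphisms of $A$, each of size at most $X$ and defect at most $\varepsilon\le1$. Suppose that $e_i-e_j\in[\cA,\cA]$. Then $\dim A_i=\dim A_j$, and there is an approximate homomorphism $(M,R)\colon A_i\to A_j$ with $R$ injective, of size $\poly$ and defect at most $\varepsilon\exp(\poly)$.
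\end{lemma}
\begin{proof}
Taking traces shows that $\dim e_iV=\dim e_jV$ for every finite-dimensional left $\cA$-module $V$. In particular $\dim A_i=\dim A_j$. Since $e_iV=\Hom_\cA(\cA e_i,V)$, the projective modules $\cA e_i$ and $\cA e_j$ have isomorphic maximal semisimple quotients, and are therefore isomorphic. Thus $e_j\cA e_i$ contains an isomorphism $\Lambda_{A_i}\otimes\Q\to\Lambda_{A_j}\otimes\Q$.

The algebra $\cA$ has dimension at most $4X^2$, so it has a basis of words $R_\beta$ in the generators, each of length at most $4X^2$. The determinant of $\sum_\beta c_\beta e_jR_\beta e_i$, as a map from $\Lambda_{A_i}\otimes\Q$ to $\Lambda_{A_j}\otimes\Q$, is a nonzero polynomial in the $c_\beta$ of degree at most $2X$. It is nonzero at some integer point with $0\le c_\beta\le2X$. Form the same combination of the same words in the pairs. Its size is bounded by \eqref{eq:subadd}, and its defect by repeated use of
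\[
\|MM'-RR'\|\le\|M-R\|\,\|M'\|+\|R\|\,\|M'-R'\|.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:criterion}
There is an absolute effective constant $c_0$ with the following property. Let $A_1,A_2$ be bounded by $X$. Let $\cA$ be generated by $e_1,e_2$ and the second components of some approximate endomorphisms of $A_1\times A_2$, each of size at most $X$ and defect at most $\exp(-X^{c_0})$. If $e_1-e_2\in[\cA,\cA]$, then $A_1$ and $A_2$ are isogenous over $K$.
\end{proposition}
\begin{proof}
The implied constants in this proof do not depend on $c_0$. Taking traces gives $\dim A_1=\dim A_2$. By Proposition~\ref{prop:gens}, $\Hom_K(A_1,A_2)\otimes\Q$ has a basis of homomorphisms of moderate norm. A suitable combination $\varphi$ of them, with integer coefficients between $0$ and $2X$, has the largest possible rank. Put $B_1=(\ker\varphi)^0$ and $B_2=(\ker\varphi^\dagger)^0$. Then $A_i$ is $K$-isogenous to $\varphi(A_1)\times B_i$ for $i=1,2$. We have $\Hom_K(B_1,B_2)=0$, since a nonzero map $B_1\to B_2$ could be used to increase the rank of $\varphi$. Suppose that $A_1$ and $A_2$ are not $K$-isogenous, so that $\dim B_1=\dim B_2\ge1$.

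The lattices $\Lambda_{B_i}$ are kernels of integer matrices with moderate entries, so they have moderate covolume. By \eqref{eq:subvariety}, $h(B_i)\le\poly$. Zarhin's trick \cite[Rem.~16.12]{MilneAV} provides principal polarizations over $K$ on
\[
A_3=(B_1\times B_1^\vee)^4\qquad\text{and}\qquad A_4=(B_2\times B_2^\vee)^4 .
\]
These varieties have heights $8h(B_1)$ and $8h(B_2)$. So $A_3$, $A_4$ and $A=A_1\times A_2\times A_3\times A_4$ are bounded by $\poly$, and $\Hom_K(A_3,A_4)=0$.

Extend the given approximate endomorphisms to $A$ by zero, and let $\cA'$ be the algebra generated by $\cA$ and $\End_K(A)$. By Proposition~\ref{prop:gens}, the new generators may be taken to have size $\poly$ and defect $0$. The varieties $A_1^8\times A_4$ and $A_2^8\times A_3$ are $K$-isogenous. Write an isogeny and its inverse as $9\times9$ matrices $(a_{ij})$ and $(b_{ji})$ over $\End_K(A)\otimes\Q$. Then
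\[
(8e_1+e_4)-(8e_2+e_3)=\sum_{i,j}(b_{ji}a_{ij}-a_{ij}b_{ji})\in[\cA',\cA'].
\]
Since $e_1-e_2\in[\cA',\cA']$, we get $e_3-e_4\in[\cA',\cA']$. Lemma~\ref{lem:commutator} now gives an approximate homomorphism $A_3\to A_4$ with $R$ injective, of size $\poly$ and defect at most $\exp(-X^{c_0}+\poly)$. For large $c_0$ this contradicts Lemma~\ref{lem:coprime}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
The index $q$ of the image of $R$ and the norm of $R^{-1}$ are moderate, so $M$ is invertible when $c$ is large. By \eqref{eq:inverse}, the pair $(qM^{-1},qR^{-1})$ has size $\poly$. Since $M^{-1}-R^{-1}=M^{-1}(R-M)R^{-1}$, its defect is at most $\exp(-X^c+\poly)$. Regard this pair and $(M,R)$ as approximate endomorphisms of $A_1\times A_2$. Then $e_1-e_2=R^{-1}R-RR^{-1}$, and Proposition~\ref{prop:criterion} applies with $X$ replaced by a fixed power of $X$.
\end{proof}

\subsubsection*{Application to isogeny testing}
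Suppose we have a list of very accurate approximate endomorphisms of $A_1\times A_2$ whose span contains every $K$-endomorphism. We need not know which members of the list are exact. The varieties are $K$-isogenous if and only if $e_1-e_2\in[\cA,\cA]$, and this is a question of linear algebra over $\Q$.

\subsection{Differentials and periods of plane curves}\label{sec:curves}

In this subsection $X$ bounds the length of the description of $K$ and of a curve $C\colon f=0$ of degree $n$. Let $J$ be the Jacobian of $C$, with its canonical principal polarization, and let $g=\dim J$. The computations below are familiar in practice, but we need bounds that are uniform in $n$ and $K$. We freely use polynomial-time linear algebra and factorization over number fields \cite{Lenstra}, and polynomial-time approximation of complex roots. We also use Liouville's inequality, which shows that the conjugates of a nonzero element of $\Z[\alpha]$ with moderate coordinates have moderate inverses.

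A search through $O(n^4)$ lines with small integer coefficients finds one that meets the projective closure of $f=0$ in $n$ distinct points. Move it to infinity, apply a small shear, and rescale $y$. We may then assume that $f\in\Z[\alpha][x,y]$ is monic of degree $n$ in $y$, has total degree $n$, and defines a curve that is smooth at infinity. Let $\Delta(x)\ne0$ be the discriminant of $f$ with respect to $y$.

Every regular differential on $C$ has the form $P\,dx/f_y$ with $\deg P\le n-3$, and every differential of this form is regular except possibly above the roots of $\Delta$. By induction on $k$, the $k$th derivative of $P/f_y$ with respect to $x$ along $C$ is
\begin{equation}\label{eq:derivs}
P^{[k]}/f_y^{2k+1},
\end{equation}
where $P^{[k]}$ is a polynomial that can be computed in time polynomial in $k$, $X$ and the length of $P$.

\begin{lemma}\label{lem:diff}
In time $\poly$ one can compute $P_1,\dots,P_g\in\Z[\alpha][x,y]$ such that the $\omega_i=P_i\,dx/f_y$ form a basis of $H^0(C,\Omega^1)$.
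\end{lemma}
\begin{proof}
Let $a$ be a root of $\Delta$. A rational function $\psi$ on $C$ has Puiseux expansions in $x-a$, whose exponents have denominator at most $n$. The differential $\psi\,dx$ is regular above $a$ if and only if all these exponents exceed $-1$.

Let $\OO_a=K(a)[x]_{(x-a)}[y]/(f)$. Its elements have no negative exponents. It contains every function whose exponents are all at least $n^2$, because $\deg\Delta\le n^2$ and $\Delta$ multiplies the integral closure of $\OO_a$ into $\OO_a$. Put
\[
\mathcal Q_a=\prod_\beta\Bigl((x-a)\frac{d}{dx}-\beta\Bigr),
\]
where $\beta$ runs over the $O(n^4)$ rational numbers in $(-1,n^2)$ with denominator at most $n$. This operator removes exactly the terms whose exponents lie in $(-1,n^2)$. Hence $\psi\,dx$ is regular above $a$ if and only if $\mathcal Q_a\psi\in\OO_a$.

Take $\psi=P/f_y$. Using \eqref{eq:derivs} and the fact that $\Delta/f_y\in K[x,y]/(f)$, we can write $\mathcal Q_a\psi$ as a polynomial of degree less than $n$ in $y$, divided by a power of $\Delta$. Membership in $\OO_a$ means that the numerator is divisible by the appropriate power of $x-a$. This is a linear system in the coefficients of $P$, of size $\poly$. We impose it for one root $a$ of each irreducible factor of $\Delta$ over $K$, solve over $K$, and clear denominators.
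\end{proof}

Let $\Phi\colon K^g\to\Lie(J)$ be the isomorphism given by the basis dual to $\omega_1,\dots,\omega_g$, where $K^g$ has its standard norms.

\begin{lemma}\label{lem:height}
The heights $h(J)$, $h(\Phi)$ and $h(\Phi^{-1})$ are at most $\poly$.
\end{lemma}
\begin{proof}
By \eqref{eq:inverse} and Bost's lower bound, it suffices to bound $h(\Phi)$. This is also the height of the transpose of $\Phi$, which sends $\omega=\sum c_i\omega_i=P\,dx/f_y$ to $(c_i)$. By Cramer's rule, $(c_i)$ is obtained from the coefficients of $P$ by a linear map of height $\poly$. So it suffices to bound the height of the map $\omega\mapsto P$.

We first consider the finite places. Let $\mathcal C$ be a regular semistable model of $C$ over $\OO_{K'}$. The dual of the integral Lie algebra of $J$ is $H^0(\mathcal C,\omega_{\mathcal C})$; see \cite[\S9.7]{BLR}. Let $\mathcal Y\subseteq\mathbb P^2_{\OO_{K'}}$ be the flat curve defined by $f$. Blowing up closed points of $\mathcal C$ gives a regular model $\mathcal C'$ with a proper birational morphism to $\mathcal Y$. Pullback and the trace map of duality give inclusions
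\[
H^0(\mathcal C,\omega_{\mathcal C})\subseteq H^0(\mathcal C',\omega_{\mathcal C'})\subseteq H^0(\mathcal Y,\omega_{\mathcal Y}).
\]
By adjunction, the last module consists of the $P\,dx/f_y$ with $P\in\OO_{K'}[x,y]$ of degree at most $n-3$. Thus $\omega\mapsto P$ has norm at most $1$ at every finite place.

At an infinite place the dual of the Riemann norm is given by $\|\omega\|^2=\frac i2\int\omega\wedge\overline\omega$. Let $y_j(x)$ be the roots of $f(x,y)$, and let $\psi_j(x)\,dx$ be the corresponding branches of $\omega$. Lagrange interpolation gives
\[
P(x,y)=\sum_{j=1}^n\psi_j(x)\prod_{i\ne j}(y-y_i(x)).
\]
The products are moderate on the bidisc $|x|,|y|\le1$, and the integral of $\sum_j|\psi_j|^2$ over $|x|\le1$ is at most $\|\omega\|^2$. So the $L^2$ norm of $P$ on the bidisc is at most $\exp(\poly)\|\omega\|$. Monomials are orthogonal there, so the coefficients of $P$ satisfy a bound of the same shape.
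\end{proof}

\begin{lemma}\label{lem:periods}
There are periods $\lambda_1,\dots,\lambda_{2g}\in\Lambda_J$ of moderate length, spanning a sublattice of moderate index, such that the matrix $\Pi=(\int_{\lambda_j}\omega_i)$ can be computed to within $2^{-N}$ in time $(X+N)^{O(1)}$.
\end{lemma}
\begin{proof}
The distinct complex roots $a_1,\dots,a_k$ of $\Delta$ are roots of a nonzero integer polynomial of degree $\poly$ with moderate coefficients. So they are moderate, as are the inverses of their differences. For each pair $a_j\ne a_l$, at most one integer $0\le m\le k^2$ satisfies
\[
|\mathrm{Re}((1+mi)(a_j-a_l))|<|a_j-a_l|/(3+2k^2).
\]
We can therefore find a direction in which the projections of the $a_j$ are separated by $\exp(-\poly)$. Draw a ladder with $k+1$ rungs transverse to this direction, so that each of its $k$ cells contains one root. We can take its vertices in $\Q(i)$ with $\poly$ digits, and its distance from the roots to be at least $\exp(-\poly)$. The ladder is a deformation retract of $\C-\{a_1,\dots,a_k\}$. Its preimage in $C(\C)$ is a graph with $\poly$ edges, whose fundamental cycles generate $H_1(C(\C),\Z)$.

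Cut each edge of the ladder into pieces whose lengths are between $1/16$ and $1/8$ of the distance from their starting point to the nearest root; the last piece may be shorter. There are $\poly$ pieces, since $\int|dx|/|x-a_j|\le\poly$ along each edge. Consider the disc about a starting point whose radius is half the distance to the nearest root. There the functions $y_j$ and $1/\Delta$ are holomorphic and moderate. The same then holds for $1/(y_j-y_l)$ and for the branches of $\omega_i/dx$. Hence $N+\poly$ terms of their Taylor series suffice to integrate along the piece and to continue the branches to the next piece. By \eqref{eq:derivs}, these terms can be computed from the values of the $y_j$ at the center, taken to $(X+N)^{O(1)}$ digits. We obtain the periods of all the fundamental cycles, and they are moderate.

The period vector of $\lambda$ is $\Phi^{-1}\lambda$, and $\Phi^{\pm1}$ have moderate norm by Lemma~\ref{lem:height} and \eqref{eq:subadd}. By Theorem~\ref{thm:GR}(1) and Minkowski's theorem, the real Gram determinant of any set of period vectors is either $0$ or at least $\exp(-\poly)$. So $\poly$ digits suffice to select $2g$ independent cycles greedily, and the selection does not depend on $N$. They span a sublattice of moderate index because $\Lambda_J$ has covolume $1$.
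\end{proof}

\section{Existing algorithms}\label{sec:old}

We now review the known approaches to the Problem, concentrating on how they behave as the genus $g$ grows. Most were designed for a fixed or small genus, where they can be far more practical than ours.

\subsection{Achter's algorithm}
Achter \cite[Lemma~1.2]{Achter} makes an argument of Faltings effective. Two abelian varieties are isogenous if their reductions are isogenous at all good primes of norm up to an explicit bound. The bound comes from the Chebotarev density theorem for an extension of $K$ of degree up to $\nu=\#\mathrm{GL}_{2g}(\mathbb F_\ell)^2$, where $\ell$ is a prime of good reduction. Under GRH it is roughly quadratic in $\nu$, and so exponential in $g^2$. Without GRH it is exponential in the length of the input already for $g=1$.

\subsection{Tests based on $L$-functions}
Much smaller primes suffice if one assumes analytic continuation, a functional equation and the Riemann hypothesis for the Rankin--Selberg $L$-functions of the two Jacobians. Nonisogenous varieties with conductors $N_1$ and $N_2$ then have different Frobenius traces at a prime of norm $O(\log^2(2N_1N_2))$, for fixed $K$; see the introduction of \cite{BFK}. A positive answer from the resulting test depends on these conjectures, and even the analytic continuation is unknown in general.

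\subsection{Isogeny estimates}
Masser and W\"ustholz \cite{MW2} bound the least degree of an isogeny by a polynomial in $h(A_1)$ and $d$, for each fixed $g$. For elliptic curves, \cite[Thm.~1.4]{GR} reduces the question of isogeny over $\overline K$ to checking polynomially many modular equations. In general the exponent in these estimates grows with $g$. They bound the number of digits in the matrix of an isogeny, as in Proposition~\ref{prop:gens}, but they do not give polynomial bounds for its defining equations.

\subsection{Numerical methods}
The use of periods and lattice reduction to find homomorphisms between Jacobians is due to van Wamelen \cite{vW}, and was developed for arbitrary genus by Costa, Mascot, Sijsling and Voight \cite{CMSV}. Steps 2--4 of our algorithm are a version of their numerical search. They certify a candidate by computing a divisor on $C_1\times C_2$, at a cost that is at least the degree of this divisor.

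An alternative is to certify numerical relations with a separation bound, as Lairez and Sert\"oz do for quartic surfaces \cite{LS}. For periods of curves such bounds follow from \cite{BG}; see also the discussion in \cite[\S1.1]{SOW}. The precision they require is at least exponential in $g$. Proposition~\ref{prop:criterion} needs only polynomial precision. Its conclusion is weaker, since it does not assert that the relations are exact, but it is all that the Problem requires.

\section{A polynomial-time algorithm}\label{sec:new}

The algorithm uses two absolute integer constants $c_1$ and $c_2$, which are fixed in the proof of Theorem~\ref{thm:correct}. We write $X$ for the length of the input, and we choose any embedding of $K$ in $\C$.

\begin{algorithm}\label{alg:main}
Given curves $C_1,C_2$ over $K=\Q(\alpha)$ with Jacobians $J_1,J_2$, return \true{} if $J_1$ and $J_2$ are isogenous over $K$, and \false{} otherwise.
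\end{algorithm}

\noindent Let $b=X^{c_1}$ and $N=X^{c_2}$.
\begin{enumerate}[\hspace{1em}1.]
\item Compute bases of regular differentials on $C_1$ and $C_2$ (Lemma~\ref{lem:diff}). If their sizes differ, return \false. If both are empty, return \true. Otherwise let $g$ be their common size.
\item Let $\Pi=\mathrm{diag}(\Pi_1,\Pi_2)\in\C^{2g\times4g}$, with $\Pi_i$ as in Lemma~\ref{lem:periods}. Identify $\Mat_{2g}(\Z[\alpha])\times\Mat_{4g}(\Z)$ with $\Z^k$, and define
\[
\Psi\colon\Z^k\to\C^{2g\times4g}=\R^{16g^2},\qquad(\mathsf M,\mathsf R)\mapsto\mathsf M\Pi-\Pi\mathsf R .
\]
Compute a rational matrix $\widetilde\Psi$ with $\|\Psi-\widetilde\Psi\|\le2^{-N}$.
\item Compute an LLL-reduced basis of $\Z^k$ for the quadratic form $Q(v)=\|v\|^2+4^N\|\widetilde\Psi v\|^2$.
\item Let $\mathcal B$ be the set of basis vectors $v$ with $Q(v)\le2^{k+1}4^b$.
\item Compute a basis of the subalgebra $\cA\subseteq\Mat_{4g}(\Q)$ generated by $e_1=\mathrm{diag}(I_{2g},0)$, $e_2=\mathrm{diag}(0,I_{2g})$, and the matrices $\mathsf R$ with $(\mathsf M,\mathsf R)\in\mathcal B$.
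\item Return \true{} if $e_1-e_2\in[\cA,\cA]$, and \false{} otherwise.
\end{enumerate}

\begin{theorem}\label{thm:correct}
For suitable effective $c_1$ and $c_2$, Algorithm~\ref{alg:main} returns \true{} if and only if $J_1$ and $J_2$ are isogenous over $K$.
\end{theorem}
\begin{proof}
The answers given in step 1 are clearly correct. Put $A=J_1\times J_2$. By Lemma~\ref{lem:height}, $J_1$, $J_2$ and $A$ are bounded by $\poly$. Let $\Phi\colon K^{2g}\to\Lie(A)$ be the sum of the two maps in that lemma. The columns of $\Phi\Pi$ are a basis of a sublattice $\Lambda'\subseteq\Lambda_A$ of moderate index $q$, and we use this basis to identify $\Mat_{4g}(\Q)$ with $\End(\Lambda_A\otimes\Q)$. The basis vectors have moderate length and $\covol\Lambda'\ge1$, so the change of coordinates and its inverse have moderate norm.

We first choose $c_1$ so that $\cA$ contains $\End_K(A)\otimes\Q$. Let $\varphi$ be one of the generators given by Proposition~\ref{prop:gens}. The matrix of $q\varphi$ on $\Lambda'$ is integral and moderate. The matrix $\Phi^{-1}\circ d\varphi\circ\Phi$ has entries in $K$ of height $\poly$. These entries have moderate conjugates and a moderate common denominator, and $\mathrm{disc}(\alpha)\OO_K\subseteq\Z[\alpha]$. So a positive integer multiple of $\varphi$ is represented by a vector $v\in\Z^k$ of moderate length with $\Psi v=0$. Choose $c_1$ so that $\|v\|\le2^b$ for all these generators. Then $Q(v)\le2\cdot4^b$, whatever the value of $N$.

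Let $v_1,\dots,v_k$ be the reduced basis, with Gram--Schmidt vectors $v_i^*$. Let $j$ be the largest index that occurs in the expansion of $v$. For $i\le j$ we have
\[
Q(v_i)\le2^{j-1}Q(v_j^*)\le2^kQ(v)
\]
by \cite[(1.7)]{LLL}. Thus $v$ lies in the span of $\mathcal B$, and $\End_K(A)\otimes\Q\subseteq\cA$. If $\varphi\colon J_1\to J_2$ is a $K$-isogeny, then $e_1-e_2=\varphi^{-1}\varphi-\varphi\varphi^{-1}$ lies in $[\cA,\cA]$, and the algorithm returns \true.

For the converse, note that every $v=(\mathsf M,\mathsf R)\in\mathcal B$ satisfies
\[
\|v\|\le2^{b+k}\qquad\text{and}\qquad\|\Psi v\|\le\|\widetilde\Psi v\|+2^{-N}\|v\|\le2^{b+k+1-N}.
\]
The matrix $q\mathsf R$ preserves $\Lambda_A$, so $(q\Phi\mathsf M\Phi^{-1},q\mathsf R)$ is an approximate endomorphism of $A$. Its size is $\poly$ and its defect is at most $2^{-N}\exp(\poly)$, where the implied constants depend on $c_1$ but not on $c_2$. We can therefore choose $c_2$ so that Proposition~\ref{prop:criterion} applies to these pairs, with $X$ replaced by a fixed power of $X$. If the algorithm returns \true, then $J_1$ and $J_2$ are isogenous over $K$.
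\end{proof}

\begin{theorem}\label{thm:complexity}
Algorithm~\ref{alg:main} can be implemented deterministically using $\poly$ bit operations.
\end{theorem}
\begin{proof}
Steps 1 and 2 are covered by Lemmas~\ref{lem:diff} and~\ref{lem:periods}. The lattice in step 3 has rank $k=4g^2d+16g^2\le\poly$, and the coefficients of $Q$ have $\poly$ digits, so its reduction takes time $\poly$ by \cite{LLL}. In step 5 we start with the identity matrix, repeatedly multiply the words found so far by the generators, and keep a product only if it enlarges the span. This yields a basis of at most $16g^2$ words, each of length at most $16g^2$, whose entries have $\poly$ digits. The commutators of pairs of basis elements span $[\cA,\cA]$, so step 6 amounts to solving one rational linear system of size $\poly$.
\end{proof}

Theorems~\ref{thm:correct} and~\ref{thm:complexity} together prove Theorem~\ref{thm:main}.

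\begin{proof}[Proof of Corollary~\ref{cor:L}]
Let $C/K$ be defined by $f$, with Jacobian $J$. Regarded as a curve over $\Q$, it has Jacobian $\mathrm{Res}_{K/\Q}J$, which has the same $L$-function as $J$ \cite{Milne}. As a curve over $\Q$ it is defined by the norm of $f(x+a\alpha,y+a'\alpha)$, for any integers $a,a'$ that make this norm squarefree. The translations that take one irreducible plane curve to another lie on a single line. So the unsuitable pairs $(a,a')$ lie on $\poly$ lines, and a suitable pair can be found by a search of polynomial length. By \cite{Faltings}, two abelian varieties over $\Q$ have the same $L$-function if and only if they are isogenous over $\Q$, so Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}
The same translation argument produces an equation for a disjoint union of curves. Algorithm~\ref{alg:main} can therefore compare products of Jacobians. It can also compare Prym varieties: those of the covers $C_1\to C_1'$ and $C_2\to C_2'$ are isogenous if and only if the Jacobians of $C_1\sqcup C_2'$ and $C_2\sqcup C_1'$ are.
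\end{remark}

\begin{remark}
The algorithm decides whether an isogeny exists but does not produce one, since we have not shown that the elements of $\mathcal B$ are exact. It applies over any finite extension of $K$ that is supplied with the input. It does not decide isogeny over $\overline K$ in polynomial time, because an isogeny may only be defined over an extension whose degree is exponential in $g$. The exponents in our proofs are very large. We have not tried to optimize them, and we have not implemented the algorithm.
\end{remark}

\end{document}
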